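\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Qb}{\overline{\Q}_l}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\CHb}{\overline{CH}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
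\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Degree three unramified cohomology]{Degree three unramified cohomology of elliptic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective threefold over a finite field of odd characteristic $p$, dominated by a family of genus one curves with non-constant $j$-invariant. We prove that, modulo torsion, the group of numerically trivial one-cycles on $X$ is divisible by every odd prime $l\neq p$. It follows that $H^3_{nr}(X,\Q_l/\Z_l(2))$ is finite for every such $l$ and is zero for all but finitely many $l$. It also follows that $CH^2(X)/n$ is finite for $n$ prime to $2p$, and that a weak Mordell--Weil theorem holds for zero-cycles on elliptic surfaces with non-constant $j$-invariant over global function fields. No conjecture is assumed and the base of the family is an arbitrary surface. The proof rests on a norm principle for points of an elliptic curve in Kummer extensions defined by an abelian variety.
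\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over a finite field $k$ of characteristic $p$ and let $l\ne p$ be a prime. If $X$ is a surface, the unramified cohomology group $H^3_{nr}(X,\Q_l/\Z_l(2))$ is zero (\cite{CTSS}). From dimension four on it can be non-zero (\cite{SS1}). The remaining case is a question of Colliot-Th\'el\`ene and Kahn (\cite{CTK}, Question 5.4).

\begin{question}\label{question}
Is $H^3_{nr}(X,\Q_l/\Z_l(2))=0$ for every smooth projective threefold $X$ over a finite field?
\end{question}

Parimala and Suresh (\cite{PS}) proved the vanishing for conic bundles over surfaces. It has since been proved for fibrations in rational surfaces over a curve (\cite{Ti}), for certain products of a curve with a $CH_0$-trivial surface (\cite{CTSc}) and, with a small restriction on $l$, for the cube of the Fermat cubic (\cite{SS2}). Tian and Xu (\cite{TX}) have proved the closely related integral Tate conjecture for one-cycles on separably rationally connected fibrations over a curve.

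The group in (\ref{question}) has a finite quotient, which is the torsion in the cokernel of the cycle map, and a divisible subgroup. The divisible subgroup is zero if numerically trivial one-cycles are torsion, as Beilinson conjectures. For all the threefolds above this is known in advance, because $CH_0$ is supported on a surface (\cite{BS}) or because the motive is of abelian type (\cite{So}, \cite{K}). Outside these two classes we know of no result on the divisible subgroup, or on the finiteness of $CH^2(X)/l$. Assuming the Tate conjecture for surfaces, Scavia and Suzuki (\cite{SS2}) show that for a liftable threefold and almost all $l$ the group in (\ref{question}) is divisible, and they leave its vanishing open.

In this paper we pass from fibrations in conics to fibrations in curves of genus one. We say that a threefold $X$ over $k$ is \emph{of elliptic type} if $k(X)$ is contained in the function field of a smooth genus one curve over $k(Y)$, where $Y$ is a surface and the $j$-invariant of the curve is transcendental over $k$. There is no condition on $Y$ or on the singular fibres, and no section is required.

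\begin{theorem}\label{main}
Let $X$ be a smooth projective threefold of elliptic type over a finite field of characteristic $p\ne2$. Let $l\neq p$ be an odd prime. Then the group of numerically trivial classes in $CH^2(X)$, modulo its torsion subgroup, is $l$-divisible.
\end{theorem}

\begin{theorem}\label{vanishing}
Let $X$ be as in \emph{(\ref{main})}. Then $H^3_{nr}(X,\Q_l/\Z_l(2))$ is finite for every odd prime $l\ne p$, and it is zero for all but finitely many $l$.
\end{theorem}

The proof gives an explicit bound for the order (\ref{bound}). We also obtain the finiteness of $CH^2(X)/n$, and of $CH_0(V)/n$ for the corresponding surfaces $V$ over global function fields, for $n$ prime to $2p$ (\ref{modn}, \ref{wmw}). We do not settle (\ref{question}) in general. For threefolds of elliptic type we do not treat $l=2$, and at finitely many odd primes we prove finiteness but not vanishing.

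Here is an outline of the proof of (\ref{main}). We reduce to a model of $C\times E$, where $C$ is a curve and $E$ an elliptic curve over a global function field. The relevant cycles are then symbols $\{Q,P\}$, with $Q$ a point of the Jacobian of $C$ and $P$ a point of $E$. As for $K_2$ of a field (\cite{Ta}), such a symbol is divisible by $l^n$ if $P$ is a norm from the extension obtained by dividing $Q$ by $l^n$. Our main step (\ref{norm}) arranges this for a fixed multiple of $P$, after replacing $Q$ by a point on a curve that moves in a linear system. A quadratic twist makes each non-trivial constituent of the extension induced from a dihedral representation, and we force all the root numbers to be $-1$. A study of the monodromy over the Iwasawa algebra then yields a curve on which the multiple of $P$ is the norm of a Selmer class and all these $L$-functions have simple zeros. By the Gross--Zagier formula over function fields (\cite{Q}), the Selmer class comes from a point.

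The use of orthogonal monodromy and the Chebotarev theorem to produce Tate classes is due to Schoen (\cite{Sc}). Root numbers in dihedral towers are studied in (\cite{MR}), and parity arguments are applied to zero-cycles on products of curves in (\cite{CSS}). Our treatment of the monodromy adapts the method of Janssen (\cite{Ja}) and Ebeling (\cite{Eb}) for vanishing lattices to a non-commutative coefficient ring.

\section{Some preliminaries}

From now on $k$ is a finite field of odd characteristic $p$ and $l\ne p$ is an odd prime. A bar over a variety denotes base change to $\bar k$, and $\sigma$ is the Frobenius element of $G_k=\mathrm{Gal}(\bar k/k)$. An \emph{odd extension} of $k$ is one of odd degree. The union of the odd extensions is infinite, so Bertini's theorems (\cite{Jo}) are available after an odd extension. For an abelian variety $A$ we write $T_A$ for its $l$-adic Tate module and $V_A=T_A\otimes\Q$. These have weight $-1$, and we use the weight bounds of (\cite{D2}) freely.

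Let $L$ be the function field of a smooth projective curve $B$ over $k$. Let $E$ be an elliptic curve over $L$ with good reduction on a non-empty affine open set $U\subset B$. Let $E_U(L)$ be the group of points whose section in the N\'eron model vanishes at every point outside $U$. It has finite index in $E(L)$. For a finite extension $M/L$ we define $E_U(M)$ using the preimage of $U$. Since $H^0(L_v,T_E)=0$, the group $H^1_c(U,T_E)=H^1_c(\bar U,T_E)^\sigma$ consists of the classes in $H^1(U,T_E)$ which are trivial at all $v\notin U$. We denote Kummer maps by $\partial$.

\begin{lemma}\label{kummer}
The map $\partial$ embeds $E_U(L)\otimes\Z_l$ in $H^1_c(U,T_E)$. A class in $H^1_c(U,T_E)$ lies in the image as soon as a non-zero multiple of it lies in $\partial(E(L)\otimes\Z_l)$.
\end{lemma}

\begin{proof}
The global and local Kummer maps are injective on $l$-adic completions and have torsion-free cokernels. The kernel of reduction at $v$ is a pro-$p$ group, so the $l$-adic completion of $E(L_v)$ is the $l$-part of the group of points of the special fibre. The lemma follows.
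\end{proof}

The following is the usual consequence of the Gross--Zagier--Zhang formula, proved over global function fields by Qiu (\cite{Q}). It is our only source of new points.

\begin{theorem}\label{gz}
Let $M_1/M_0$ be a separable quadratic extension of global fields of characteristic $p$, and $E$ an elliptic curve over $M_0$ with non-constant $j$-invariant. Let $\chi$ be an id\`ele class character of $M_1$ of finite order, trivial on the id\`eles of $M_0$. If $L(E/M_1,\chi,s)$ has a simple zero at $s=1$, then $\chi$ occurs in $E(M_1^{ab})\otimes\Qb$.
\end{theorem}

\begin{lemma}\label{sign}
Suppose that $E/L$ has good or split multiplicative reduction everywhere. Let $\kappa$ be an everywhere unramified character of $G_L$ of order two. Let $\rho$ be an orthogonal Artin representation with $\rho\otimes\kappa\simeq\rho$, on which $\ker\kappa$ acts through an $l$-group. Then the root number of $E\otimes\rho$ is $(-1)^e$, where $e=\sum_v\frac12\dim\rho^{I_v}$ and $v$ runs over the multiplicative places with $\kappa(v)=-1$.
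\end{lemma}

\begin{proof}
The local root number is $\det\rho_v(-1)$ at a good place and $\det\rho_v(-1)(-1)^{\dim\rho^{G_v}}$ at a split multiplicative place (\cite{D1}; cf. \cite{Ro}, Theorem 2). The product of the $\det\rho_v(-1)$ is $1$. For an orthogonal representation of a group of odd order, the dimension of the invariants has the same parity as the dimension. As $\dim\rho$ is even, places with $\kappa(v)=1$ contribute nothing. If $\kappa(v)=-1$, Frobenius acts on $\rho^{I_v}$ as the commuting product of an involution and an element of $l$-power order. The two eigenspaces of the involution have equal dimension because $\rho\otimes\kappa\simeq\rho$. Hence $\dim\rho^{G_v}\equiv\frac12\dim\rho^{I_v}$ modulo $2$.
\end{proof}

We also need Deligne's weak Lefschetz theorem for open varieties, a consequence of generic base change and Artin's vanishing theorem (cf. \cite{Kz}, \S3).

\begin{lemma}\label{lefschetz}
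Let $Y$ be a smooth connected locally closed subvariety of a projective space over $\bar k$ and $F$ a finite locally constant $l$-primary sheaf on $Y$. For a general hyperplane $H$ we have $H^i(Y,Y\cap H;F)=0$ for $i<\dim Y$.
\end{lemma}

\section{Vanishing cycles on surfaces}

The following data are kept throughout this section.

\noindent$\bullet$ $S$ is a smooth projective geometrically connected surface over $k$, $D$ a non-empty reduced divisor with normal crossings, $S^\circ=S\setminus D$ and $y\in S^\circ(k)$.

\noindent$\bullet$ $\pi$ is a $G_k$-stable quotient of $\pi_1(\bar S^\circ,y)$. It has a pro-$l$ subgroup of index two, and the corresponding double cover is unramified along $D$.

\noindent$\bullet$ $R=\Z_l[[\pi]]$, with the involution $\bar g=g^{-1}$. Its quotient by the radical is $\F_l\times\F_l$.

\noindent$\bullet$ $r\ge3$ is an integer such that $p$ does not divide $2r+1$.

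\noindent$\bullet$ $\cL$ is a line bundle with $\cL(-D)$ sufficiently ample in terms of $r$, and $s_0$ is a section of $\cL$ whose zeros on $D$ are simple and lie at smooth points of $D$.

\noindent$\bullet$ $\A$ is the affine space $s_0+H^0(S,\cL(-D))$ and $\cU\subset\A$ is the open set of smooth curves. $Z$ is the intersection of the geometric generic member with $S^\circ$.

All members of $\A$ meet $D$ transversally in the same points. A profinite $R$-module $F$ defines a sheaf on $\bar S^\circ$, and we put $H(F)=H^1_c(Z,F)$. Limits and tensor products are taken in the profinite sense. The group $\pi_1(\bar\cU)$ acts on $H(F)$. If $F$ is defined over $k$, so does $\pi_1(\cU)$, and an element of $\pi_1(\cU)$ is said to have \emph{degree one} if it maps to $\sigma$. Let $\Gamma$ be the image of $\pi_1(\bar\cU)$ in the automorphism group of the functor $H$.

By Bertini's theorem $\pi_1(Z)\to\pi$ is onto. For $x\in H(R)$ and $b\in F$, let $xb\in H(F)$ be the image of $x$ under $a\mapsto ab$. Fix a generator of $\Z_l(1)$. The cup product, with values in $(R\otimes F)_\pi=F$, gives a pairing $\la\ ,\ \ra:H(R)\times H(F)\to F$. It is skew-hermitian on $H(R)$, and
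\[
\la xa,w\ra=\bar a\la x,w\ra,\qquad \la x,x'b\ra=\la x,x'\ra b.
\]
For $x,x'\in H(R)$ we write $x'x^*$ for the endomorphism $w\mapsto x'\la x,w\ra$ of the functor $H$.

A member of $\A$ with exactly one node, together with a lift of the node to the $\pi$-cover and a path to the base point, defines a vanishing cycle $\pm\delta\in H(R)$ with $\la\delta,\delta\ra=0$. By the Picard--Lefschetz formula (\cite{SGA7}, XV), the local monodromy is topologically generated by $1+\delta\delta^*$. Let $\Delta$ be the set of all vanishing cycles. It is stable under $\Gamma$ and $\pi$. Let $\Lambda\subset H(R)$ be its closed span. A member with exactly two nodes defines in the same way a pair of vanishing cycles, which we call a \emph{disjoint pair}.

\begin{lemma}\label{geometry}
\emph{(a)} The group $\Gamma$ is topologically generated by the $1+\delta\delta^*$ with $\delta\in\Delta$.

\emph{(b)} Up to signs, $\Gamma$ is transitive on $\Delta$ and on the set of disjoint pairs.

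\emph{(c)} If $F$ is finitely generated, the Gysin map $H(F)\to H_1(\bar S^\circ,F)(-1)$ is surjective with kernel $\Lambda F$.
\end{lemma}

\begin{proof}
(a) For finite $F$, the monodromy on $H(F)$ can be computed on a general line in $\A$. The singular members on the line have one node, and the curve at infinity is the union of $D$ and a general member of $|\cL(-D)|$, which is nodal. The two simple $R$-modules extend to locally constant sheaves on $\bar S$, trivial on an \'etale double cover. So for them, and then for all finite $F$, inertia at infinity acts unipotently. Hence the monodromy is tame on the projective line, and it is generated by the inertia groups at the finite points.

(b) For each finite quotient of $\pi$, the members singular at one (resp.\ two) marked points, together with lifts of these points, form an affine bundle over a connected smooth variety. This parameter space is therefore irreducible.

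(c) We may assume that $F$ is finite. Let $F^\vee$ be its dual. We must show that $H^1(\bar S^\circ,F^\vee)$ maps isomorphically onto the annihilator of $\Lambda F$ in $H^1(Z,F^\vee)$. Let $f:\cZ\to\bar\A$ be the universal curve in $\bar S^\circ\times\bar\A$. It is an affine bundle over $\bar S^\circ$. The set $\cU'\subset\bar\A$ of members which are smooth or have just one node has complement of codimension at least two. By purity, $H^1(\bar S^\circ,F^\vee)=H^1(f^{-1}\cU',F^\vee)$. On $\cU'$ the sheaf $f_*F^\vee$ is constant, so its $H^1$ and $H^2$ vanish. The Leray sequence gives $H^1(\bar S^\circ,F^\vee)=H^0(\cU',R^1f_*F^\vee)$. The stalk of $R^1f_*F^\vee$ at a nodal member is the annihilator of $\delta F$. By (a), the global sections are the annihilator of $\Lambda F$.
\end{proof}

\begin{lemma}\label{tail}
After an odd extension of $k$, there are $e_1,f_1,\dots,e_r,f_r\in\Delta$ with $\la e_i,e_j\ra=\la f_i,f_j\ra=0$ and $(\la e_i,f_j\ra)$ the identity matrix, whose $\Z_l$-span $\Omega$ has the following properties.

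\emph{(a)} $(e_1,e_2)$ is a disjoint pair.

\emph{(b)} $\Gamma$ contains $\Sp(\Omega)$, acting on $H(F)=(\Omega\otimes F)\oplus\Omega^\perp$ through $\Omega$.

\emph{(c)} Some element of degree one preserves $\Omega$.
\end{lemma}

\begin{proof}
Choose local parameters $x_1,x_2$ at $y$ and a trivialization of $\cL$ near $y$. Choose $s\in\A(k)$, smooth away from $y$, and sections $t_0,\dots,t_{2r}$ of $\cL(-D)$, such that $s\equiv x_2^2-x_1^{2r+1}$ and $t_i\equiv x_1^i$ modulo $\mathfrak m_y^{2r+2}$. Consider the family $s-\sum\lambda^{2(2r+1-i)}a_it_i$ with parameters $(a,\lambda)$, and blow up $(\lambda,x_1,x_2)$ with weights $(1,2,2r+1)$. This is the usual stable reduction of the singularity. The fibre over $(a,0)$ is the normalization of $\{s=0\}$, joined at one point to the hyperelliptic curve
\[
X_2^2=X_1^{2r+1}+\textstyle\sum a_iX_1^i .
\]
This curve maps to $y$, so the $\pi$-cover splits over it. Let $\Omega\subset H(R)$ be the first cohomology of the copy through the base point. The form on $\Omega$ is unimodular with values in $\Z_l$.

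The decomposition group of the divisor $\lambda=0$ preserves $\Omega$ and surjects onto $G_k$, which gives (c). Its geometric part acts on $\Omega$ through all of $\Sp(\Omega)$, since $l$ and $p$ are odd (\cite{AP}). When the polynomial acquires one or two double roots, the resulting nodes persist on a locus of codimension at most one or two respectively, and this locus is not contained in $\lambda=0$. So $\Omega$ contains a vanishing cycle and a disjoint pair, and the latter extends to a symplectic basis. Hence every primitive vector of $\Omega$ is in $\Delta$. The corresponding transvections generate $\Sp(\Omega)$.
\end{proof}

For $u,x\in\Lambda$ with $\la u,u\ra=\la u,x\ra=0$, put $N(u,x)=xu^*+ux^*$. Its cube is zero. The Eichler transformations $\ep(u,x)=\exp N(u,x)$ satisfy
\begin{equation}\label{eichler}
\ep(u,x)\ep(u,x')=\ep\bigl(u,x+x'+\tfrac12u\la x,x'\ra\bigr),\qquad \ep(ua,x)=\ep(u,x\bar a),
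\end{equation}
and $\gamma\ep(u,x)\gamma^{-1}=\ep(\gamma u,\gamma x)$ for $\gamma\in\Gamma$. For $x,x'$ orthogonal to $\Omega$ we also have
\begin{equation}\label{bracket}
[N(e_i,x),N(e_j,x')]=N(e_j,e_i\la x,x'\ra).
\end{equation}

\begin{prop}\label{big}
Let $u$ be one of the $e_i$ or $f_i$. Then $\ep(u,x)\in\Gamma$ for all $x\in\Lambda\cap u^\perp$.
\end{prop}

\begin{proof}
\emph{Step 1: The case $x\in\Omega R$.} We have $\ep(e_1,e_2)\in\Sp(\Omega)$. For $g\in\pi$ the pair $(e_1,e_2g)$ is disjoint, so $\ep(e_1,e_2g)\in\Gamma$ by (\ref{geometry}). By \eqref{eichler}, $\ep(e_1,e_2a)\in\Gamma$ for all $a\in R$. Conjugating by $\Sp(\Omega)$, we may replace $(e_1,e_2)$ by any basis of an isotropic direct summand of rank two, for instance $(e_1,e_1+e_2)$. Another use of \eqref{eichler} gives the claim.

\smallskip
\emph{Step 2: The submodule $\Lambda_1$.} Let $X$ be the set of $x\in\Lambda\cap\Omega^\perp$ with $\ep(u,x)\in\Gamma$. By Step 1 it is a closed subgroup, and it does not depend on $u$. Conjugation by $\ep(f_1,-e_2a)$ shows that $\ep(e_1+e_2a,x)\in\Gamma$ for $x\in X$. By \eqref{eichler} and \eqref{bracket} we get $x\bar a\in X$. So $\Lambda_1=\Omega R\oplus X$ is a submodule, and for $x\in\Lambda\cap u^\perp$ we have $\ep(u,x)\in\Gamma$ if and only if $x\in\Lambda_1$. Let $\Gamma_1\subset\Gamma$ be generated by these $\ep(u,x)$. It preserves $\Lambda_1$. Conjugating $\ep(u,x)$ by $1+\delta\delta^*$, we find that
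\begin{equation}\label{stable}
\delta\la\delta,x\ra\in\Lambda_1\quad\text{for }\delta\in\Delta\cap u^\perp,\ x\in\Lambda_1\cap u^\perp.
\end{equation}
We have to prove that $\Delta\subset\Lambda_1$.

\smallskip
\emph{Step 3: For each $\delta\in\Delta$ there is $\delta'\in\Delta$ such that $\la e_1,\delta'\ra$ and $\la\delta,\delta'\ra$ are units.} This can be checked modulo the radical. In this step only, we replace $R$ by $\F_l\times\F_l$, replace $\Lambda$, $\Delta$ and $\Gamma$ by their images, and define $\Lambda_1$ for these. Any vector can now be made orthogonal to $e_1$ and $f_1$ by an element of $\Sp(\Omega)$, as $r\ge3$. By \eqref{stable}, $\Lambda_1$ is stable under all the generators of $\Gamma$. It contains $e_1$, so it equals $\Lambda$ by (\ref{geometry}). Applying the $\ep(e_1,x)$ to $f_1$, we see that $\Delta$ contains $f_1+(\Lambda\cap e_1^\perp)$. This affine space spans $\Lambda$, and $\delta$, being conjugate to $\pm e_1$, pairs to a unit with some element of $\Lambda$. So in each of the two factors the function $\la\delta,\ \ra$ is not identically zero on the affine space. This gives $\delta'$.

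\smallskip
\emph{Step 4: Conclusion.} Suppose that $\delta'\in\Delta$ and that $b=\la e_1,\delta'\ra$ is a unit. A suitable $\ep(e_1,x)$ with $x\in\Omega R$ makes $\delta'$ orthogonal to $e_2$. Then \eqref{stable}, with $u=e_2$ and $x=e_1$, shows that $\delta'\in\Lambda_1$. A further $\ep(e_1,x)$ with $x\in\Lambda_1$ brings $\delta'$ to the form $f_1b+e_1c$. As $\delta'$ is isotropic, $cb^{-1}$ is hermitian, and $\ep(e_1,-\frac12e_1cb^{-1})$ brings it to $f_1b$.

Now let $\delta\in\Delta$ and take $\delta'$ as in Step 3. Choose $\gamma\in\Gamma_1$ with $\gamma\delta'=f_1b$. Then $\la f_1,\gamma\delta\ra$ is a unit. The same argument, with $f_1$ in place of $e_1$, gives $\gamma\delta\in\Lambda_1$. Hence $\delta\in\Lambda_1$.
\end{proof}

Put $W(F)=(\bigwedge^2F)_\pi(-1)$. The cup product $H(F)\times H(F)\to W(F)$ is symmetric, and $xb\cup w=b\wedge\la x,w\ra$. We write $eF$ for $\bigoplus_ie_iF\subset H(F)$.

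\begin{lemma}\label{theta}
Let $F\subset F'$ be $R$-modules and $w\in H(F')$. Suppose that the $b_i=\la e_i,w\ra$ lie in $F$ and generate it. Then the map
\[
\theta:eF\to W(F),\qquad \textstyle\sum e_ic_i\mapsto\sum c_i\wedge b_i
\]
is surjective. If $\theta(c)=0$, there is $\gamma\in\Gamma$, trivial on $eF$, with $\gamma w=w+c$.
\end{lemma}

\begin{proof}
Let $P=R^r\to F$ be the surjection given by the $b_i$ and let $P_0$ be its kernel. Then $eF=(F\otimes P)_\pi$ is the quotient of $(P\otimes P)_\pi$ by the image of $P_0\otimes P$. Dividing further by the symmetric tensors also kills $P\otimes P_0$, and gives $W(F)$. The symmetric tensors in $(P\otimes P)_\pi$ are the hermitian matrices. So $\theta$ is onto, and $\theta(c)=0$ means that $c=\sum e_ia_{ij}b_j$ with $(a_{ij})$ hermitian. Take $\gamma=1+\sum e_ia_{ij}e_j^*$, which is a product of Eichler transformations.
\end{proof}

\begin{prop}\label{fixed}
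Let $0\to F\to F'\to F''\to0$ be an exact sequence of $R$-modules defined over $k$, with $F$ generated by at most $r/2$ elements. Let $\xi\in H(F'')$ be fixed by $\pi_1(\cU)$. Suppose that

\emph{(i)} a non-zero multiple of $\xi$ lifts to $H(F')$;

\emph{(ii)} $\sigma-1$ has finite cokernel on $H_1(\bar S^\circ,F)(-1)$;

\emph{(iii)} the map of coinvariants $W(F)_\sigma\to W(F')_\sigma$ has finite kernel.

\noindent Then there are an integer $m\ge1$, a lift $w\in H(F')$ of $m\xi$ and an element $\tau$ of degree one with $\tau w=w$. Moreover $w$ satisfies the hypothesis of \emph{(\ref{theta})}, $\tau$ preserves $eF$, and $\theta\tau=\sigma\theta$.
\end{prop}

\begin{proof}
By (\ref{tail}) there is an element $\tau_1$ of degree one which fixes the $f_i$ and multiplies the $e_i$ by a scalar. Let $b=(b_1,\dots,b_r)$ generate $F$, with $b_i=0$ for $i>r/2$, and put $w_1=\sum f_ib_i$. The tuple $\sigma b$ has the same properties, so elementary operations take $\sigma b$ to $b$. These operations are realized by the $\ep(f_i,e_ja)$ with $i\ne j$. So we may change $\tau_1$ to fix $w_1$, while it still preserves $eF$ and $\Omega^\perp$. Since $\theta(c)=c\cup w_1$, we have $\theta\tau_1=\sigma\theta$.

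As $\xi$ is fixed by $\Gamma$, it is orthogonal to $\Lambda$. So any lift of $\xi$ pairs with $\Lambda$ into $F$. By (i), (ii) and (\ref{geometry}), after replacing $\xi$ by a multiple there is a lift $w_0$ such that $u=\tau_1w_0-w_0$ lies in $\Lambda F$. Subtracting the component of $w_0$ in $\Omega\otimes F$, we may assume that $w_0$ is orthogonal to $\Omega$. Then $u=\sum x_ib_i$ with $x_i\in\Lambda\cap\Omega^\perp$.

Let $N=\sum N(e_i,x_i)$, so that $Nw_1=u$. For any integer $m$ we have $\exp(-mN)\in\Gamma$, by (\ref{big}) and \eqref{bracket}. This element is trivial on $eF$, and
\[
\exp(-mN)\,\tau_1(mw_0+w_1)=mw_0+w_1+m^2c,\qquad c=-N(w_0+\tfrac12u)\in eF.
\]
Take $m=1$ and form cup squares. We find that the image of $2\theta(c)$ in $W(F')$ is $(\sigma-1)\bigl((w_0+w_1)\cup(w_0+w_1)\bigr)$. By (iii) we can choose $m\geq1$ with $m^2\theta(c)\in(\sigma-1)W(F)$. Choose $c'\in eF$ with $\theta(m^2c+\tau_1c'-c')=0$, and put $w=mw_0+w_1+c'$. Then $\exp(-mN)\tau_1w-w$ is in the kernel of $\theta$, and (\ref{theta}) provides $\tau$.
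\end{proof}

\section{A norm principle}

In this section we work with the following data.

\noindent$\bullet$ $L$ is the function field of a smooth projective geometrically connected curve $B$ over $k$.

\noindent$\bullet$ $\kappa$ is the character of a geometrically connected \'etale double cover of $B$.

\noindent$\bullet$ $E$ and $A$ are the twists by $\kappa$ of an elliptic curve $E_0$ and a non-zero abelian variety $A_0$ over $L$, both with rational $l$-torsion.

\noindent$\bullet$ $E_0$ has good or split multiplicative reduction everywhere. It has multiplicative reduction at a place $v$ of odd degree with $\kappa(v)=-1$.

\noindent$\bullet$ $U\subset B$ is a non-empty open set on which $E$ and $A$ have good reduction.

\begin{theorem}\label{norm}
Let $Q\in A(L)$ and $P\in E_U(L)$ satisfy $\partial Q\cup\partial P=0$ in $H^2_c(\bar U,V_A\otimes V_E)$. Then there are integers $d,m\ge1$ with the following property. For every $n\ge1$ there exist finite extensions $L\subset M\subset M_n$, an integer $e$ prime to $l$, and
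\[
Q_M\in A(M),\qquad Q_n\in A(M_n),\qquad P_n\in E_U(M_n)\otimes\Z_l
\]
such that $N_{M/L}Q_M-edQ$ is torsion, $l^nQ_n=Q_M$ and $N_{M_n/M}P_n=mP$.
\end{theorem}

\begin{proof}
We may replace $Q$ by a multiple and $k$ by an odd extension, as long as these do not depend on $n$. So we assume that $v$ is rational and that $Q$ is a section of the identity component $\cA\to B$ of the N\'eron model of $A$. Let $g=\dim A$.

\smallskip
\emph{Step 1: The surface.} Embed $\cA$ in a projective space by a line bundle which is symmetric on $A$. Let $S^\circ$ be the intersection of $\cA_U$ with $g-1$ general hyperplanes. Its closure in $\cA$ meets $\cA_v$ transversally in a geometrically irreducible curve. Choose a smooth projective compactification of $S^\circ$ with normal crossings boundary, which maps to $B$ and to the projective space. Choose a general rational point $z$ on the curve above $v$. Blow up $z$, and then blow up the new node of the boundary. Call the resulting surface $S$, its boundary $D$ and the last exceptional curve $D_2$.

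Let $H$ be an ample line bundle on $S$ whose restriction to the generic fibre over $B$ is a multiple of the hyperplane class. Fix $r\ge8g$ with $2r+1$ prime to $p$. Put $\cL=H^{2a}(D_2)$ with $a$ large, and choose $s_0$ as in \S3. Let $d$ be the degree of $\cL$ on the generic fibre. The components of $D$ on which $\cL$ has odd degree are exactly $D_2$ and its two neighbours.

For a closed point $t\in\cU$ of degree $e$, let $M$ be the function field of the corresponding curve. Let $Q_M\in A(M)$ be the sum of $Q$ and the tautological point. The zero-cycle on $A$ defined by $\cL$ is rationally equivalent to its image under $-1$, so its sum is $2$-torsion. Hence $N_{M/L}Q_M-edQ$ is torsion. It remains to choose $t$.

\smallskip
\emph{Step 2: A fixed vector in the Kummer tower.} Let $Y_n\to\cA_U$ be the \'etale cover whose fibre over $x$ is $\{x':l^nx'=x+Q\}$. Let $\cP_n$ be the direct image of $\Z_l$ from $Y_n$ and $\cI_n$ the kernel of the trace $\cP_n\to\Z_l$. Let $\cP$ and $\cI$ be their inverse limits. Let $\pi$ be the image of $\pi_1(\bar\cA_U)$ acting on the $Y_n$ and on $T_E$. It contains $T_A$, acting by translations on the $Y_n$ and trivially on $T_E$. The kernel of $\kappa$ on $\pi$ is a pro-$l$ group.

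Apply (\ref{lefschetz}) to the two simple $\Z_l[[\pi]]$-modules. We get that $\bar S^\circ$ and $\bar\cA_U$ have the same $H_0$ and $H_1$ with coefficients in any $\Z_l[[\pi]]$-module. In particular $\pi$ is a quotient of $\pi_1(\bar S^\circ)$, and we are in the setting of \S3. Take
\[
F=T_E\otimes\cI,\qquad F'=T_E\otimes\cP,\qquad F''=T_E,
\]
and let $\xi$ be the pullback of $\partial P$. As a $T_A$-module, $\cI$ is the augmentation ideal of $\Z_l[[T_A]]$. So $F$ has $4g$ generators, and $H_j(T_A,\cI)=\bigwedge^{j+1}T_A$. We check the conditions of (\ref{fixed}).

(i) The obstruction to lifting $\xi$ lies in $H^2_c(Z,F)=H^2_c(\bar U,T_E\otimes T_A)$. Pushing $\cP$ out along $\cI\to T_A$ gives the Kummer extension of the point $x+Q$. By the projection formula and Step 1, the obstruction is $\pm d\,\partial Q\cup\partial P$ up to torsion. So it is torsion.

(ii) The group $H_1(\bar\cA_U,F)(-1)$ is built from subquotients of $H^1_c(\bar U,T_E\otimes T_A)$ and $H^2_c(\bar U,T_E\otimes\bigwedge^2T_A)$. Both are finitely generated and have weights at most $-1$.

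(iii) Since $l$ is odd, it is enough to treat tensor squares in place of exterior squares. There is an exact sequence
\[
0\to\textstyle\bigwedge^2T_A\to(\cI\otimes\cI)_{T_A}\to(\cI\otimes\cP)_{T_A}\to T_A\to0.
\]
Its third term is the augmentation ideal of $(\cP\otimes\cP)_{T_A}=\Z_l[[T_A]]$, which is an equivariant direct summand. Tensor with $\Theta=T_E\otimes T_E(-1)$, which has weight $0$, and take coinvariants under $\pi_1(U)$. The kernel in question is built from subquotients of $H_0(\pi_1(U),\Theta\otimes\bigwedge^2T_A)$ and $H_1(\pi_1(U),\Theta\otimes T_A)=H^2_c(U,\Theta\otimes T_A(1))$. Both are finite by weights.

So (\ref{fixed}) gives $m$, $w$ and $\tau$. Now fix $n$, put $F_n=T_E\otimes\cI_n$, and replace $w$ by its image in $H(T_E\otimes\cP_n)$. Rationally, $w$ is the sum of a multiple of the pullback of $\xi$ and a vector $w^\circ\in H(F_n)\otimes\Q$.

\smallskip
\emph{Step 3: The orthogonal spaces.} We have $\cI_n\otimes\Qb=\bigoplus\rho_o$, where $o$ runs over the $\pi$-orbits of non-trivial characters of $A[l^n]$. Some element of $\pi$ acts on $A[l^n]$ as $-1$, so each $\rho_o$ is orthogonal. The geometric monodromy of $V_E$ is open in $\mathrm{SL}_2$, so the $V_E\otimes\rho_o$ are irreducible, symplectic and pairwise non-isomorphic. Frobenius permutes the orbits $o$. For an orbit $O$ of characters under the arithmetic fundamental group, put $\rho_O=\bigoplus_{o\subset O}\rho_o$. The number of elements of $O$ is twice a power of $l$. The stabilizer of a character lies in $\ker\kappa$, so $\rho_O\otimes\kappa\simeq\rho_O$.

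The space $H(F_n)\otimes\Q$ carries a symmetric form invariant under $\pi_1(\cU)$. Its radical is the sum of the inertia invariants at the boundary points. There $\Gamma$ acts trivially and Frobenius has negative weights, so $\gamma\tau-1$ is invertible on the radical for all $\gamma\in\Gamma$. Let $\mathbb H$ be the quotient by the radical. Over $\Qb$ it is an orthogonal sum $\bigoplus\mathbb H_o$, and we put $\mathbb H_O=\bigoplus_{o\subset O}\mathbb H_o$. For a closed point $t$, the action of its Frobenius $\tau_t$ on $\mathbb H_O$ gives $L(E/M\otimes\rho_O,s)$. The order of vanishing at $s=1$ is the multiplicity of the eigenvalue $1$.

The image of $\Gamma$ in $\mathrm{GL}(\mathbb H)$ is open in the $\Q_l$-points of a form of $\prod\mathrm{SO}(\mathbb H_o)$. Indeed, $\cI_n\otimes\Q$ has no homology on the fibres of $\cA_U$, so $\Lambda F_n$ spans $\mathbb H$ by (\ref{geometry}). The Lie algebra of the image contains the $N(u,xa)$ of (\ref{big}). Over $\Qb$ we may take for $a$ any endomorphism of rank one of a single $V_E\otimes\rho_o$. We get all the elements $xb\wedge ub'$ of $\bigwedge^2\mathbb H_o=\mathfrak{so}(\mathbb H_o)$. For $u=e_1$ and $u=f_1$ they span the nilradicals of two opposite parabolic subalgebras, and so they generate $\mathfrak{so}(\mathbb H_o)$.

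We may assume that every component $w_o\in\mathbb H_o$ of $w^\circ$ is anisotropic. For $W(F_n)\otimes\Qb=\bigoplus_o\Qb$, with $\sigma$ permuting the coordinates, and the coordinates of $w^\circ\cup w^\circ$ are the norms of the $w_o$. Given $\omega\in W(F_n)^\sigma$, choose $c\in eF_n$ with $\theta(c)=\omega$. By (\ref{theta}), $w+c$ is again fixed by an element of degree one. Passing from $w$ to $w+c$ adds $2\omega$ to $w^\circ\cup w^\circ$, and a general $\omega$ makes all the coordinates non-zero.

\smallskip
\emph{Step 4: If $t$ has odd degree, every $E/M\otimes\rho_O$ has root number $-1$.} Since $\rho_O\otimes\kappa\simeq\rho_O$, we may apply (\ref{sign}) to $E_0$. The curve meets $D$ transversally, so the dimension of the inertia invariants of $\rho_O$ at one of its boundary points depends only on the component $D_i$ of $D$ through that point. Suppose that $D_i$ lies over $v'\in B$. If $\kappa(v')=1$, then $\kappa$ is trivial at all points of the curve on $D_i$. If $\kappa(v')=-1$, then $\kappa$ is non-trivial exactly at the points of odd degree over $k(v')$. The number of these has the parity of the degree of $\cL|_{D_i}$ over $k(v')$. So only $D_2$ and its two neighbours contribute.

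The inertia groups of these three components have the same image $I$ in $\pi$. This is the procyclic $l$-group coming from the tame local fundamental group at $z$. Multiplication by $l^n$ on $\cA$ is \'etale and surjective, so $I$ fixes a point in the fibre of $Y_n$. Hence $\dim\rho_O^I$ is the number of orbits of $I$ on $O$. Half of this is the number of orbits on $O/\{\pm1\}$, which is odd because $I$ is an $l$-group and $O/\{\pm1\}$ has $l$-power order. The three odd contributions give the root number $-1$.

By the Chebotarev theorem, it follows that $\det(-\tau'\mid\mathbb H_O)=-1$ for every $\tau'\in\pi_1(\cU)$ of odd degree. In particular $\tau'$ has a non-zero fixed vector in every $\mathbb H_O$.

\smallskip
\emph{Step 5: The choice of the curve.} For each $O$ choose one $o\subset O$. Let $\tau_o$ be the restriction to $\mathbb H_o$ of the smallest positive power of $\tau$ which preserves it. The eigenvalue $1$ has the same multiplicity for $\tau$ on $\mathbb H_O$ as for $\tau_o$. Now $\tau_o$ fixes $w_o$, and $\det(-\tau_o)=1$ on $w_o^\perp$. So the coset $\mathrm{SO}(w_o^\perp)\tau_o$ contains an element acting as $-1$ on $w_o^\perp$, and its general element has no eigenvalue $1$ there.

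By Step 3 there is therefore $\gamma\in\Gamma$, as close to $1$ as we wish and fixing all the $w_o$, such that $1$ is a simple eigenvalue of $\gamma\tau$ on every $\mathbb H_O$. As $\gamma\tau-1$ is invertible on the radical, $\gamma\tau$ fixes a vector of $H(F_n)\otimes\Q$ close to $w^\circ$. By Step 4, the eigenvalue $1$ remains simple on every $\mathbb H_O$ for all $\tau'$ near $\gamma\tau$. So the fixed space of $\tau'$ has constant dimension and varies continuously. The Chebotarev theorem now gives a closed point $t$, of degree $e$ prime to $2l$, such that

\noindent$\bullet$ each $L(E/M\otimes\rho_O,s)$ has a simple zero at $s=1$;

\noindent$\bullet$ $\tau_t$ fixes a vector $w_t\in w+H(F_n)$.

Let $M_n$ be the function field of the preimage of the curve in $Y_n$ and $Q_n$ the tautological point, so that $l^nQ_n=Q_M$. We view $w_t$ as a class in $H^1_c$ of this preimage with coefficients in $T_E$. Its trace to $M$ is $m\,\partial P$.

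Fix a character $\chi\in O$. Let $M_1$ and $M_0$ be the fixed fields of the stabilizers in $G_M$ of $\chi$ and of $\{\chi,\chi^{-1}\}$. The action of $G_{M_0}$ on the sum of the two corresponding lines of $\rho_O$ factors through the dihedral group $\Z/l^n\rtimes\{\pm1\}$. So $\rho_O$ is induced from a character of $G_{M_1}$ which has odd order and is inverted by $\mathrm{Gal}(M_1/M_0)$. Such a character is trivial on the id\`eles of $M_0$. By (\ref{gz}), the line $\mathbb H_O^{\tau_t}$ comes from $E(M_n)\otimes\Qb$. This holds for all $O$, so a multiple of $w_t$ comes from $E(M_n)\otimes\Z_l$. By (\ref{kummer}), $w_t=\partial P_n$ with $P_n\in E_U(M_n)\otimes\Z_l$, and $N_{M_n/M}P_n=mP$.
\end{proof}

\section{The unramified $H^3$ of elliptic fibrations over surfaces}

For a smooth projective threefold $X$, let $\CHb(X)$ be $CH_1(X)$ modulo torsion. Call an element of $CH_1(X)\otimes\Q$ \emph{negligible} if some non-zero multiple of it lies in $\bigcap_nl^n\CHb(X)$. Negligible classes form a subspace and are numerically trivial. Theorem (\ref{main}) says that numerically trivial classes are negligible.

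\begin{lemma}\label{dominate}
Let $X\dashrightarrow X'$ be a dominant rational map of smooth projective threefolds over $k$, not necessarily geometrically connected. If numerically trivial classes are negligible on $X$, then they are negligible on $X'$.
\end{lemma}

\begin{proof}
Let $G$ be the closure of the graph and $d$ the degree. The correspondence $G\circ{}^tG-d\Delta_{X'}$ vanishes over the generic point of the target. Rationally, its action on one-cycles therefore factors through divisors on smooth projective surfaces. A numerically trivial divisor class over a finite field is torsion. So $dz=G_*G^*z$ modulo torsion for numerically trivial $z$, and $G^*z$ is numerically trivial.
\end{proof}

After a finite extension, a genus one curve becomes an elliptic curve defined over the field generated by its $j$-invariant. So a threefold of elliptic type is dominated by a model of $C\times_KE$. Here $K=k(B)$ is a global function field, $C$ is a smooth projective geometrically connected curve of genus at least two, and $E$ is an elliptic curve with non-constant $j$-invariant. Let $J$ be the Jacobian of $C$. By (\ref{dominate}) we may enlarge $K$ and $k$ and assume the following.

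\noindent$\bullet$ $C$ has a rational point $x_0$. The groups $J[l]$ and $E[l]$, and all geometric homomorphisms $J\to E$, are rational over $K$.

\noindent$\bullet$ The minimal regular models $\cC$ and $\cE$ over $B$ are semistable. Their singular fibres lie over rational points, and have rational nodes and smooth geometrically irreducible components. Let $U$ be the complement of these points.

\noindent$\bullet$ There is a geometrically connected \'etale double cover of $B$, with function field $K'$ and character $\kappa$, such that $\kappa(v)=-1$ for a multiplicative place $v$ of $E$. To arrange this, take $B$ of positive genus and twist a cover by the quadratic extension of $k$ if necessary.

The threefold $\cC\times_B\cE$ has only ordinary double points, at the pairs of nodes. Blowing up the components of its singular fibres in turn gives a projective small resolution $X$ (cf. \cite{GS}, \S6). It is enough to prove (\ref{main}) for this $X$.

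For a finite extension $M/K$, let $B_M$ be its smooth projective curve. Let $E^0(M)$ be the group of points which reduce to the identity component everywhere. A point $(x,P)\in(C\times E)(M)$ gives a map $B_M\to X$ and hence a cycle $[x,P]$. For a closed point $x$ of $C_M$ and $P\in E^0(M)$, we form these cycles over $M(x)$ and put
\[
\{x,P\}_M=[x,P]-[x,-P]\in\CHb(X).
\]

\begin{lemma}\label{symbols}
This defines a bi-additive pairing $\Pic(C_M)\times E^0(M)\to\CHb(X)$. For a finite extension $M'/M$ it satisfies $\{N\mathfrak d',P\}_M=\{\mathfrak d',P\}_{M'}$ and $\{\mathfrak d,NP'\}_M=\{\mathfrak d,P'\}_{M'}$.
\end{lemma}

\begin{proof}
The points $\pm P$ define morphisms to $X$ from a regular model of $C_M$ dominating $\cC$. A principal divisor on $C_M$ extends to one on the model by adding vertical curves. A vertical curve contributes its product with the difference of two points in the identity component of a fibre of $\cE$, which is torsion. So the symbol factors through $\Pic(C_M)$. The first projection formula holds by definition.

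Additivity in $P$ and the second projection formula each amount to the vanishing of the image of a certain horizontal divisor on the minimal model of $E$ over $B_{M(x)}$. This divisor lies in the identity component and is principal on the generic fibre, so its class is pulled back from the base. It also changes sign under $-1$. Hence twice the divisor is principal, and its image in $X$ is torsion.
\end{proof}

Call a finite extension $L/K$ \emph{admissible} if $K'\not\subset L\bar k$ and $L$ has an unramified place of odd degree over $v$. Write $L'=LK'$. The twists by $\kappa$ have groups of points $J^\kappa(L)\subset J(L')$ and $E^\kappa_U(L)\subset E^0(L')$. Let $\Sigma_L\subset CH_1(X)\otimes\Q$ be the span of the $\{Q,P\}_{L'}$ with $Q\in J^\kappa(L)$ and $P\in E^\kappa_U(L)$. By (\ref{symbols}) it increases with $L$.

\begin{prop}\label{rank}
For admissible $L$, the dimension of $\Sigma_L$ modulo negligible classes is at most $h=\rk\Hom(J,E)$.
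\end{prop}

\begin{proof}
The hypotheses of \S4 hold for $J^\kappa$ and $E^\kappa$ over $L$. Suppose that $\partial Q\cup\partial P=0$. With the notation of (\ref{norm}), we have in $\CHb(X)\otimes\Z_l$
\[
edm\{Q,P\}_{L'}=\{Q_M,mP\}_{MK'}=\{Q_M,P_n\}_{M_nK'}=l^n\{Q_n,P_n\}_{M_nK'}.
\]
As $d$ and $m$ do not depend on $n$ and $e$ is prime to $l$, the symbol $\{Q,P\}_{L'}$ is negligible.

Up to isogeny $J=E^h\times J_0$, with no non-zero geometric homomorphism $J_0\to E$. The class $\partial Q\cup\partial P$ is fixed by Frobenius. For $Q\in J_0^\kappa(L)$ it lies in a space whose Frobenius coinvariants are dual to $\Hom_{G_L}(V_{J_0},V_E)$. This is zero by Zarhin's theorem (\cite{Za}), so the class is zero. On each factor $E^\kappa$ the cup product is, up to sign, the $\Q$-valued height pairing. The kernel of a bilinear form is spanned by pure tensors, so each factor contributes at most one dimension.
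\end{proof}

Let $\Sigma_0\subset CH_1(X)\otimes\Q$ be the span of

\noindent$\bullet$ the curves in the zero section of $X\to\cC$;

\noindent$\bullet$ the components of the fibres of $X\to\cC$ over closed points other than the nodes of the fibres of $\cC$;

\noindent$\bullet$ the $\{x_0,P\}_K$ with $P\in E^0(K)$.

\begin{lemma}\label{generate}
Every finite subset of $CH_1(X)\otimes\Q$ lies in $\Sigma_0+\Sigma_L$ for some admissible $L$.
\end{lemma}

\begin{proof}
Let $(x,P)\in(C\times E)(M)$, and suppose that $x:B_M\to\cC$ avoids the nodes. Choose $c\geq1$ with $cP\in E_U(M)$. A linear equivalence on the generic fibre of $\cE\times_BB_M$ gives
\begin{equation}\label{curve}
2c[x,P]\equiv\{x,cP\}_M\pmod{\Sigma_0}.
\end{equation}
With (\ref{symbols}), this shows that every curve in $x_0\times_B\cE$ has its class in $\Sigma_0$. Suppose now that $M=L'$ with $L$ admissible, and that $P\in E^\kappa(L)$. If $x'$ is the conjugate of $x$ over $L$, then $2\{x,cP\}_{L'}=\{x-x',cP\}_{L'}$. So $[x,P]\in\Sigma_0+\Sigma_L$. We move arbitrary curves to curves of this kind.

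Let $Y$ be the twist by $\kappa$ of $\cC\times_B\cC\times_B\cE$ for the involution $(x,x',P)\mapsto(x',x,-P)$. Its \'etale double cover $Y'$ maps to $\cC\times_B\cE$ by $(x,P)$. Let $Y_2\subset Y$ be the surface where $x$ or $x'$ is a node. Let $Y_1\subset Y_2$ be the curve where $P$ is a node as well.

By the moving lemma, $CH_1(X)\otimes\Q$ is spanned by integral curves $Z$ whose image in $\cC$ avoids the nodes. Lift $Z$ to $Y'$ by taking $x'=x_0$, and let $Z_0$ be the image in $Y\setminus Y_2$. After an odd extension of $k$, choose a rational point $y_0\notin Z_0$ above $v$ at which $Y\to B$ is smooth. Two general hypersurfaces of large degree through $Z_0$ and $y_0$ cut out a surface disjoint from $Y_1$, with geometrically irreducible generic fibre over $B$. On this surface a third such hypersurface cuts out $Z_0+Z_1$, and a general hypersurface of the same degree through $y_0$ cuts out a curve $Z_2$. By Bertini's theorem, $Z_1$ and $Z_2$ avoid $Y_2$ and are \'etale over $B$ at $y_0$. Each can also be chosen to remain geometrically irreducible on any prescribed irreducible finite cover of $\bar B$.

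Pull the relation $Z_0\sim Z_2-Z_1$ back to $Y'$ and push it forward to $X$. This is possible because the surface maps to the regular locus of $\cC\times_B\cE$. It expresses a multiple of $Z$ in terms of curves in $x_0\times_B\cE$ and the images of the double covers of $Z_1$ and $Z_2$. These images are of the kind considered above.

Given finitely many curves $Z$, choose the $Z_i$ successively, each linearly disjoint over $K\bar k$ from the compositum of $K'$ with the earlier function fields. The points $y_0$ embed all these fields in an unramified extension of $K_v$ of odd degree. Their compositum $L$ there is admissible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\nu$ be the number of pairs consisting of a component of a fibre of $\cC$ and a non-identity component of the fibre of $\cE$ over the same point. Zero-cycles of degree zero on $\cC$, and on the components of its fibres, are torsion. So the fibre components in the definition of $\Sigma_0$ span at most $1+\nu$ dimensions. By (\ref{rank}) and (\ref{generate}), the quotient of $CH_1(X)\otimes\Q$ by the negligible classes has dimension at most
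\[
\rk\Pic(\cC)+1+\nu+\rk E(K)+h.
\]
This is the rank of $\Pic(X)$. Indeed, the divisors which do not dominate $\cC$ span a subgroup of rank $\rk\Pic(\cC)+\nu$. The quotient is $\Z\oplus E(K(C))$, and $E(K(C))=E(K)\oplus\Hom(J,E)$. The rank of $\Pic(X)$ is also the dimension of the space of one-cycles modulo numerical equivalence. Hence every numerically trivial class is negligible.
\end{proof}

Now let $X$ be any threefold as in (\ref{main}). Let $N_1(X)$ and $N^1(X)$ be the lattices of one-cycles and of divisors modulo numerical equivalence. Let $\mathrm{disc}(X)$ be the determinant of the intersection pairing between them, a non-zero integer.

\begin{theorem}\label{bound}
For every odd prime $l\ne p$, the group $H^3_{nr}(X,\Q_l/\Z_l(2))$ is finite, and its order divides $\mathrm{disc}(X)\cdot\#H^3_{\acute et}(X,\Q_l/\Z_l(2))$.
\end{theorem}

\begin{proof}
There is an exact sequence (\cite{BO})
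\[
H^3_{\acute et}(X,\Q_l/\Z_l(2))\to H^3_{nr}(X,\Q_l/\Z_l(2))\to CH^2(X)\otimes\Q_l/\Z_l\to H^4_{\acute et}(X,\Q_l/\Z_l(2)).
\]
The first group is finite (\cite{CTSS}, Th\'eor\`eme 2). By (\ref{main}) the third group is $N_1(X)\otimes\Q_l/\Z_l$. The kernel of the last map is contained in the kernel of the intersection map to $\Hom(N^1(X),\Q_l/\Z_l)$, whose order is the $l$-part of $\mathrm{disc}(X)$.
\end{proof}

The group $H^3_{\acute et}(X,\Q_l/\Z_l(2))$ is zero for all but finitely many $l$ (\cite{CTSS}, Th\'eor\`eme 2). So (\ref{bound}) implies (\ref{vanishing}).

\section{Zero-cycles and the integral Tate conjecture}

Bass's conjecture predicts that the Chow groups of a variety over a finitely generated field are finitely generated. For threefolds of elliptic type we obtain the corresponding finiteness modulo $n$.

\begin{cor}\label{modn}
Let $X$ be as in \emph{(\ref{main})}. Then $CH^2(X)/n$ is finite for every $n$ prime to $2p$.
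\end{cor}

\begin{proof}
We may take $n=l$. The $l$-primary torsion of $CH^2(X)$ is finite (\cite{CTSS}). By (\ref{main}), $\CHb(X)$ is an extension of a lattice by an $l$-divisible group.
\end{proof}

\begin{cor}\label{wmw}
Let $V$ be a smooth projective geometrically connected surface over a global field $K$ of characteristic $p>2$. Suppose that, over $\bar K$, $V$ is dominated by a fibration in genus one curves whose $j$-invariant is transcendental over $\F_p$. Then $CH_0(V)/n$ is finite for every $n$ prime to $2p$.
\end{cor}

\begin{proof}
By (\cite{CP}), $V$ is the generic fibre of a fibration over a curve whose total space $X$ is a smooth projective threefold. This threefold is of elliptic type, and $CH_1(X)\to CH_0(V)$ is surjective.
\end{proof}

At the remaining odd primes, Question (\ref{question}) becomes a case of the integral Tate conjecture.

\begin{cor}
Let $X$ and $l$ be as in \emph{(\ref{main})}. Then $H^3_{nr}(X,\Q_l/\Z_l(2))$ is isomorphic to the torsion subgroup of the cokernel of the cycle map $CH^2(X)\otimes\Z_l\to H^4(X,\Z_l(2))$. In particular, it is zero if this map is surjective or if $H^4(X,\Z_l(2))$ is torsion-free.
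\end{cor}

\begin{proof}
By (\cite{CTK}, Th\'eor\`eme 2.2), this torsion subgroup is the quotient of $H^3_{nr}$ by its maximal divisible subgroup. The latter is zero by (\ref{bound}).
\end{proof}

\begin{example}
Let $Y$ be any surface over a finite field of characteristic $p>3$. Let $a,b\in k(Y)^*$ with $a^3/b^2$ non-constant. Theorems (\ref{main}) and (\ref{vanishing}) apply to every smooth projective model of $y^2=x^3+ax+b$, or of a torsor under this curve. Corollary (\ref{wmw}) applies to the product of any curve with a non-isotrivial elliptic curve. It also applies to every surface with a non-isotrivial elliptic pencil, in particular to K3 surfaces with such a pencil.
\end{example}

\end{document}
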